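\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{asm}{Assumption}
\renewcommand{\theasm}{(\Alph{asm})}
\renewcommand{\thepart}{\Roman{part}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\wt}{\widetilde}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\diag}{\operatorname{diag}}
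\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Residual Diffusivity for Smooth Periodic Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A tracer carried by a periodic incompressible flow, with molecular diffusivity $\kappa$, spreads on large scales like a Brownian motion. Simulations going back to the 1990s suggest that, for chaotic flows, the effective diffusivity of this motion can have a finite and non-zero limit as $\kappa\to0$. We prove that this happens. We construct a $C^\infty$ planar flow, periodic in space and time, whose effective diffusivity converges at a power rate to a positive multiple of the identity. We also obtain a $C^\infty$ steady flow in three dimensions with the same property transversally to its mean. The main tool is a continuity theorem of Keller--Liverani type for the asymptotic variance. It tolerates invariant islands, and it holds jointly in time and in $\kappa$.
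\end{abstract}
\keywords{residual diffusivity, chaotic advection, homogenization, Doeblin--Fortet inequality, pseudo-Anosov maps}
\subjclass[2020]{76R50, 35B27, 37E30, 37C30, 60J60}
\maketitle
\tableofcontents

\section{Introduction}

Since the work of Taylor \cite{Taylor21,Taylor53}, the spreading of a substance in a moving fluid has been summarized by a single matrix, the effective diffusivity. This matrix is used to model the transport of heat and pollutants in the atmosphere and the ocean, dispersion in porous media, and turbulent combustion; see the survey \cite{MK}. In these applications molecular diffusion is very weak, so the relevant question is how the effective diffusivity behaves as molecular diffusion disappears.

The basic model is a particle in the plane satisfying
\begin{equation}\label{eq:SDE}
dY_s=u(Y_s,s)\,ds+\sqrt{2\kappa}\,dW_s .
\end{equation}
Here $W$ is a Brownian motion, $\kappa>0$, and $u$ is smooth, divergence free, of zero mean, and periodic in space and time. By periodic homogenization \cite{BLP}, $Y$ is asymptotically a Brownian motion. Its covariance is $2D_\kappa$, where
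\[
e\cdot D_\kappa e=\lim_{s\to\infty}\frac{\E|e\cdot(Y_s-Y_0)|^2}{2s}.
\]
For steady planar flows, the behaviour as $\kappa\to0$ is well understood. Open streamlines make $D_\kappa$ grow like $\kappa^{-1}$ in one direction, while in cellular flows it decays like $\kappa^{1/2}$ \cite{Childress,FP,Koralov}.

Time-periodic flows can have chaotic trajectories, and a third behaviour is expected for them. Biferale, Crisanti, Vergassola and Vulpiani \cite{BCVV} found numerically that $D_\kappa$ may stay bounded away from zero and infinity as $\kappa\to0$. This is called \emph{residual diffusivity}. It is discussed in \cite{MK} and has been observed in many later computations, for example \cite{MCXZG,LXY,WXZ}. Iyer and Nolen \cite{IN}, and Cooperman, Iyer and Nolen \cite{CIN}, proved it for discrete-time models and drew attention to the lack of a proof for \eqref{eq:SDE}. To our knowledge, it has not been established for any smooth periodic flow.

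There are two obstacles. One is that $D_\kappa$ involves correlations up to times of order $\kappa^{-1}$, whereas noisy and noiseless trajectories stay together only for a time of order $\log(1/\kappa)$. The other is that the period map of a flow is isotopic to the identity. It is therefore never an Anosov map of the torus, and one has to expect a chaotic sea interspersed with islands. Noise carries particles in and out of these islands.

In this paper, we construct a $C^\infty$ flow $u$ for which
\begin{equation}\label{eq:intro}
D_\kappa=d\cdot\mathrm{Id}+\cO(\kappa^\alpha)\qquad\text{with } d>0 \text{ and } \alpha>0;
\end{equation}
see Theorem \ref{thm:main}. The constant $d$ is the diffusivity of the deterministic motion. Moreover, the mean square displacement in any direction is asymptotic to $2ds$ whenever $s\to\infty$ and $\kappa\to0$, with no relation between the two. The same proof yields a steady flow in three dimensions with transverse residual diffusivity; see Corollary \ref{cor:3D}. We do not treat the particular trigonometric flows used in the simulations.

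Our approach is modelled on that of Fernando and Zou \cite{FZ}. In order to justify a bootstrap, they show that the asymptotic moments of a dynamical system are continuous along a family of perturbations, and that its limit theorems hold jointly in time and in the parameter. Following Keller and Liverani \cite{KL}, they use three ingredients: a spectral gap for the unperturbed system, a Doeblin--Fortet inequality in a strong norm for the perturbed ones, and smallness of the perturbation in a weak sense only. We take $\kappa$ as the parameter. The theorems of \cite{FZ,KL} do not apply as stated, because the islands destroy the spectral gap. Instead, we carry out their scheme directly on the resolvent, and only in the sea. The new ingredient is a Doeblin--Fortet inequality that needs no information about the islands (Lemma \ref{lem:DF}). It is not uniform in $\kappa$, but it improves on the energy estimate by a power of $\kappa$, and this is enough.

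Several earlier results are close to ours, and we explain how they differ. First, in \cite{IN,CIN} advection is replaced by jumps under an expanding Bernoulli map. Such maps are not invertible and do not come from a velocity field.

Second, for Anosov diffeomorphisms and flows, the spectrum of the transfer operator is stable under small noise \cite{GL,DZ}, and this implies that asymptotic variances converge. These results require uniform hyperbolicity on the whole phase space.

Finally, mixing that is uniform in $\kappa$ is known for certain random velocity fields \cite{BBP}. The optimal dissipation time is known for a time-periodic Lipschitz field \cite{ELM}, and anomalous dissipation is known for a H\"older field \cite{AV}. In contrast, our field is deterministic, periodic and infinitely differentiable.

The dynamical building blocks are classical. We start from Thurston's construction of pseudo-Anosov maps \cite{Thurston}, and make the map smooth by opening its singular points into discs. This kind of surgery goes back to Katok \cite{Katok} and Przytycki \cite{Prz}; we use it in the form employed by Berger and Turaev \cite{BT}.

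The paper has two parts. Part \ref{part:I} proves the continuity theorem. The assumptions and their dynamical consequences are in Section \ref{sec:asm}, and the estimates for the noisy system are in Section \ref{sec:res}. Part \ref{part:II} applies it. The flow is constructed in Section \ref{sec:constr}, and \eqref{eq:intro} is proved in Section \ref{sec:main}.

\section{Notation and Preliminaries}\label{sec:not}

Let $\T=\R/\Z$ and $M=\T^2\times\T$, with points $(x,t)$ and Lebesgue measure. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the inner product and the norm of $L^2(M)$. A \emph{velocity field} is a map $u\in C^\infty(M,\R^2)$ such that $\operatorname{div}_xu=0$ and $\int_{\T^2}u(x,t)\,dx=0$ for all $t$. Put
\[
X=\partial_t+u\cdot\nabla_x,
\]
and let $\vp_s$ be the flow of $X$ on $M$. This flow preserves volume, so $X$ is skew-symmetric. The \emph{period map} $\wt F:\R^2\to\R^2$ sends the position of a fluid particle at time $0$ to its position at time $1$. It projects to a map $F:\T^2\to\T^2$.

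To cover two and three dimensions at once, fix $\sigma\in\{0,1\}$ and consider
\begin{equation}\label{eq:process}
dY_s=u(Y_s,\tau_s)\,ds+\sqrt{2\kappa}\,dW_s,\qquad d\tau_s=ds+\sigma\sqrt{2\k\kappa}\,dW'_s,
\end{equation}
where $W$ and $W'$ are independent Brownian motions and $(Y_0,\tau_0)$ is uniform on $[0,1)^3$. For $\sigma=0$, this is \eqref{eq:SDE} with a random initial time. For $\sigma=1$, it is diffusion in the steady flow $(u,1)$ on $\R^3$. We set
\[
\nabla=(\partial_{x_1},\partial_{x_2},\sigma\partial_t),\qquad \Delta=\nabla\cdot\nabla .
\]
The projection $Q_s$ of $(Y_s,\tau_s)$ to $M$ is a stationary Markov process with generator $X+\kappa\Delta$.

Fix a unit vector $e\in\R^2$, and put
\[
w_0=e\cdot u,\qquad m_\kappa(s)=\E|e\cdot(Y_s-Y_0)|^2,\qquad D_\kappa(e)=\lim_{s\to\infty}\frac{m_\kappa(s)}{2s}.
\]
Given the Brownian paths, the solution map of \eqref{eq:process} preserves volume. Hence each $Q_s$ is independent of $W$, and
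\begin{equation}\label{eq:TK}
m_\kappa(s)=2\kappa s+2\int_0^s(s-s')\,\E[w_0(Q_0)w_0(Q_{s'})]\,ds'.
\end{equation}
For $z>0$ and $\kappa>0$, let $f$ be the unique solution on $M$ of
\begin{equation}\label{eq:res}
(z+X-\kappa\Delta)f=w_0,\qquad\text{and put}\qquad G_\kappa(z)=\la w_0,f\ra .
\end{equation}
The function $f$ is smooth by parabolic or elliptic regularity, and $G_\kappa$ is the Laplace transform of the correlation in \eqref{eq:TK}. For fixed $\kappa>0$ this correlation decays exponentially, because $w_0$ has zero mean in $x$. Therefore
\begin{equation}\label{eq:Laplace}
z^2\int_0^\infty e^{-zs}m_\kappa(s)\,ds=2\kappa+2G_\kappa(z),\qquad D_\kappa(e)=\kappa+\lim_{z\downarrow0}G_\kappa(z).
\end{equation}
This is the usual effective diffusivity; for $\kappa>0$ it does not depend on the initial distribution \cite{BLP}.

\begin{defin}[Residual diffusivity]
The field $u$ has \emph{residual diffusivity} in the direction $e$ if
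\[
0<\liminf_{\kappa\to0}D_\kappa(e)\le\limsup_{\kappa\to0}D_\kappa(e)<\infty .
\]
\end{defin}

A \emph{half-translation surface} is a closed surface $S$ with a finite set $P$ such that $S\setminus P$ has charts $(\xi,\eta)$ whose transitions are translations or half-turns, and each point of $P$ is a cone point with angle in $\pi\mathbb N$. A \emph{linear pseudo-Anosov map} is a homeomorphism $\Phi$ of $S$ that preserves $P$ and is affine in charts, with derivative $\pm\diag(e^\gamma,e^{-\gamma})$ for some $\gamma>0$. The $\xi$-lines are the unstable leaves and the $\eta$-lines are the stable leaves. A leaf issuing from a point of $P$ is a separatrix. We use two standard facts.
\begin{itemize}
\item[(F1)] After passing, if needed, to the double cover on which the leaves are orientable, $\Phi$ has a finite Markov partition into rectangles. The coding by a mixing subshift of finite type is finite-to-one and almost everywhere one-to-one, and normalized area corresponds to a Markov measure \cite[Expos\'e 10]{FLP}.
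\item[(F2)] For a mixing Markov measure on a subshift of finite type, a H\"older function with zero mean and zero asymptotic variance is the coboundary of a continuous function \cite[Proposition 4.12]{PP}. In particular, its sum along every periodic orbit vanishes.
\end{itemize}

Throughout, $C$ and $c$ denote positive constants that may change from line to line. They may depend on $u$ and $e$, but never on $\kappa$ or $z$. We fix a smooth non-increasing function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

\part{Continuity of the Effective Diffusivity}\label{part:I}

In this part, we show that $D_\kappa$ converges to the deterministic diffusivity when the period map consists of a pseudo-Anosov sea and finitely many islands. The following local model explains why such a map can be smooth.

\begin{exmp}[Opening a saddle into a circle]\label{ex:saddle}
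Near a cone point of angle $k\pi$, use polar coordinates $(\xi,\eta)=\rho(\cos\vt,\sin\vt)$ with $\vt\in\R/k\pi\Z$. Put $r=\rho^2/2$, so that the area form is $dr\wedge d\vt$. The linear flow $\dot\xi=\gamma\xi$, $\dot\eta=-\gamma\eta$ becomes
\begin{equation}\label{eq:saddle}
\dot r=2\gamma r\cos2\vt,\qquad \dot\vt=-\gamma\sin2\vt .
\end{equation}
This is the Hamiltonian flow of $\gamma r\sin2\vt=\gamma\xi\eta$. It extends smoothly to $r\le0$, and the cone point has turned into the invariant circle $\{r=0\}$. We denote this flow by $\Psi_s$.
\end{exmp}

\section{Dynamical Assumptions}\label{sec:asm}

\begin{asm}\label{asm:A}
There is a linear pseudo-Anosov map $\Phi$ of a half-translation surface $(S,P)$ that fixes each point of $P$ and each separatrix. There are disjoint closed discs $I_p\subset\T^2$, $p\in P$, with smooth boundaries, and there is an area-preserving diffeomorphism $\Pi$ from $\Omega_0=\T^2\setminus\bigcup_pI_p$ onto $S\setminus P$. These satisfy:
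\begin{enumerate}
\item $F(\Omega_0)=\Omega_0$ and $\Pi\circ F=\Phi\circ\Pi$ on $\Omega_0$;
\item for each $p$, the pull-backs by $\Pi$ of the coordinates $(r,\vt)$ around $p$ extend to smooth coordinates on a neighbourhood of $\partial I_p$, with $\partial I_p=\{r=0\}$.
\end{enumerate}
\end{asm}

\begin{asm}\label{asm:B}
Each connected component of the preimage of $\bigcup_pI_p$ in $\R^2$ is mapped onto itself by $\wt F$.
\end{asm}

We call $\Omega_0$ the \emph{sea} and the discs $I_p$ the \emph{islands}. Assumption \ref{asm:B} says that islands do not travel, which excludes ballistic transport. Nothing is assumed about the motion inside the islands. Both assumptions are in force for the rest of Part \ref{part:I}.

\subsection{Geometry of the sea}

Let $\Omega\subset M$ be the open invariant set swept out by $\Omega_0\times\{0\}$, and let $\Omega_t\subset\T^2$ be its fibre at time $t$. We give $\Omega_t$ the flat charts of $S$, composed with $\Pi\circ\vp_{-t}$ on the right and with $\diag(e^{\gamma t},e^{-\gamma t})$ on the left. By Assumption \ref{asm:A}(1), this structure is $1$-periodic in $t$.

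Let $U=\partial_\xi$ and $V=\partial_\eta$. These are smooth vector fields on $\Omega$, tangent to the fibres and defined up to sign. All our estimates are insensitive to the sign; when we integrate by parts, we do so on the double cover where $U$ is single-valued. By construction,
\begin{equation}\label{eq:comm}
d\vp_s\,U=e^{\gamma s}U,\qquad d\vp_s\,V=e^{-\gamma s}V,\qquad [X,U]=-\gamma U .
\end{equation}

Near $\partial I_p$ we have $F=\Psi_1$ on the side of the sea. So the polar coordinates of the fibres give coordinates $(r,\vt,t)$ on a collar $\{0\le\rho<\rho_0\}$ of each component of $\partial\Omega$, and these coordinates are smooth up to the boundary. In the collars, the volume is $dr\,d\vt\,dt$, the field $X$ is $\partial_t$ plus \eqref{eq:saddle}, and
\begin{equation}\label{eq:UV}
U=\rho\cos\vt\,\partial_r-\frac{\sin\vt}{\rho}\,\partial_\vt,\qquad V=\rho\sin\vt\,\partial_r+\frac{\cos\vt}{\rho}\,\partial_\vt .
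\end{equation}
We set $\rho=\rho_0$ on the rest of $\Omega$. Then, for every smooth $g$,
\begin{equation}\label{eq:compare}
|Ug|+|Vg|\le\frac C\rho|\nabla_xg|,\qquad |\nabla g|\le\frac C\rho\big(|Ug|+|Vg|\big)+C|Xg| .
\end{equation}
Also, $\{\rho\le\delta\}$ has area at most $C\delta^2$ in each fibre. In particular $\rho^{-1}$ is integrable, and $\rho^{-2}$ fails to be integrable only logarithmically.

\subsection{Decay of correlations}

For $v\in C^1(\Omega_t)$, put $\|v\|_\Lip=\sup(|v|+|Uv|+|Vv|)$. The first lemma is the form in which we use the spectral gap of the unperturbed system. It involves a strong norm and a weak norm of $g$, and its proof is the classical one.

\begin{lem}\label{lem:mix}
Let $t\in\T$ and $0\le T_1\le T_2$. If $g\in C^1(\Omega_t)$, and $v\in C^1(\Omega_{t+T_2})$ has zero mean, then
\[
\Big|\int_{\Omega_t}g\cdot v\circ\vp_{T_2}\,dx\Big|\le C\Big(e^{-\gamma T_1}\|Ug\|_{L^1(\Omega_t)}+e^{-c(T_2-T_1)}\|g\|_{L^1(\Omega_t)}\Big)\|v\|_\Lip .
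\]
\end{lem}

\begin{proof}
Flowing for a time at most $1$ changes these norms by bounded factors. So it suffices to prove the estimate for $\Phi^n$ on the cover in (F1), with integers $0\le m\le n$ in place of $T_1\le T_2$. We may assume that $\|v\|_\Lip=1$.

Let $\omega_j$ be the rectangle visited at time $j$, and let $\cF_m$ be generated by $(\omega_j)_{j\le m}$. The atoms of $\cF_m$ are unstable segments of length at most $Ce^{-\gamma m}$, and the conditional measures are normalized length. The one-dimensional Poincar\'e inequality gives
\[
\|g-\E(g|\cF_m)\|_{L^1}\le Ce^{-\gamma m}\|Ug\|_{L^1}.
\]
Next, let $k=\lfloor(n-m)/2\rfloor$ and $v^{(k)}=\E(v\,|\,\omega_{-k},\dots,\omega_k)$. Then $|v-v^{(k)}|\le Ce^{-\gamma k}$. The function $v^{(k)}\circ\Phi^n$ has zero mean and depends only on the $\omega_j$ with $j\ge n-k$. Since $(\omega_j)$ is a finite mixing Markov chain, $|\E(v^{(k)}\circ\Phi^n|\cF_m)|\le Ce^{-c(n-k-m)}$. Hence $|\E(v\circ\Phi^n|\cF_m)|\le Ce^{-c(n-m)}$. The lemma follows on splitting $g$ into $g-\E(g|\cF_m)$ and $\E(g|\cF_m)$.
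\end{proof}

We also need a version for the Euclidean $H^1$ norm.

\begin{lem}\label{lem:H1}
Let $s\ge0$, and let $g_1,g_2\in C^1(\T^2)$ have zero mean on $\Omega_t$ and $\Omega_{t+s}$, respectively. Then
\[
\Big|\int_{\Omega_t}g_1\cdot g_2\circ\vp_s\,dx\Big|\le Ce^{-cs}\|\nabla_xg_1\|_{L^2(\T^2)}\|\nabla_xg_2\|_{L^2(\T^2)} .
\]
\end{lem}

\begin{proof}
Normalize both gradient norms to $1$. By the Poincar\'e inequality, $\|g_i\|_{L^2(\T^2)}\le C$. For small $\delta$, let $g_i^\delta$ be a mollification of $g_i$ at scale $\delta$. Then $\|g_i-g_i^\delta\|_{L^2}\le C\delta$ and $\|g_i^\delta\|_{C^1}\le C\delta^{-1}$.

On the relevant fibre, put $\hat g_i=(1-\chi(\rho/\delta^2))\,g_i^\delta$. The cutoff acts on a set of area $\cO(\delta^4)$, so $\hat g_i$ is within $C\delta$ of $g_i$ in $L^2$ of that fibre. By \eqref{eq:compare}, $\|\hat g_i\|_\Lip\le C\delta^{-3}$. Subtract from $\hat g_2$ its mean, which is $\cO(\delta)$, and apply Lemma \ref{lem:mix} with $T_1=s/2$ and $T_2=s$. This bounds the integral by $C\delta+C\delta^{-6}e^{-cs}$. Now take $\delta$ to be a small multiple of $e^{-cs/7}$.
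\end{proof}

\subsection{The deterministic diffusivity}

The observable $w_0$ does not vanish on the islands. Assumption \ref{asm:B} allows us to correct this with a coboundary.

\begin{lem}\label{lem:w}
There is $h\in C^\infty(M)$ such that $w=w_0+Xh$ has compact support in $\Omega$ and zero mean on every fibre. For $s\ge0$,
\begin{gather}
|\la w,w\circ\vp_s\ra|+|\la h,w\circ\vp_s\ra|\le Ce^{-cs},\label{eq:wcorr}\\
\|\nabla(w\circ\vp_s)\|\le C(1+s)^{1/2}e^{\gamma s}.\label{eq:wgrad}
\end{gather}
Moreover,
\begin{equation}\label{eq:D0}
D_0(e)=\int_0^\infty\la w,w\circ\vp_s\ra\,ds=\lim_{n\to\infty}\frac1{2n}\int_{\T^2}|e\cdot(\wt F^nx-x)|^2\,dx .
\end{equation}
\end{lem}

\begin{proof}
Each component of $M\setminus\Omega$ is a solid torus swept out by an island. Its fundamental group is generated by a loop that follows a trajectory for one period and closes up inside the island. By Assumption \ref{asm:B}, the closed form $e\cdot dx$ has zero integral along this loop. So there is $h\in C^\infty(M)$ with $dh=-e\cdot dx$ on a neighbourhood of $M\setminus\Omega$.

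Choose $\beta\in C_c^\infty(\Omega)$ with $\int\beta(x,t)\,dx=1$ for all $t$. After subtracting $\beta(x,t)\int h(x',t)\,dx'$ from $h$, we may assume that $\int h(x,t)\,dx=0$ for all $t$. Then $w=(e\cdot dx+dh)(X)$ has compact support in $\Omega$, and
\[
\int w\,dx=\int e\cdot u\,dx+\frac d{dt}\int h\,dx+\int u\cdot\nabla_xh\,dx=0 .
\]

Since $\rho^{-1}$ is integrable, $Uh\in L^1(\Omega)$. So \eqref{eq:wcorr} follows from Lemma \ref{lem:mix} with $T_1=s/2$ and $T_2=s$.

By \eqref{eq:comm} and \eqref{eq:compare}, $|\nabla(w\circ\vp_s)|\le Ce^{\gamma s}/\rho$ on $\Omega$. In the collars $|X\rho|\le\gamma\rho$, so $w\circ\vp_s$ is supported in $\{\rho\ge ce^{-\gamma s}\}$. The integral of $\rho^{-2}=(2r)^{-1}$ over this set is at most $C(1+s)$. This proves \eqref{eq:wgrad}.

When $\kappa=0$, we have $e\cdot(Y_s-Y_0)=\int_0^sw(Q_{s'})\,ds'+\cO(1)$. Together with \eqref{eq:wcorr}, this shows that the limit $D_0(e)$ exists and gives the first equality in \eqref{eq:D0}. Moving the initial time to $0$ preserves the uniform distribution of the position and changes the displacement by $\cO(1)$. This gives the second equality.
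\end{proof}

\section{Uniform Estimates for the Resolvent}\label{sec:res}

In this section, $0<z\le1$ and $0<\kappa\le\kappa_0$, where $\kappa_0$ is a small constant. The function $f$ solves \eqref{eq:res}. Pairing \eqref{eq:res} with $f$ gives
\begin{equation}\label{eq:energy}
z\|f\|^2+\kappa\|\nabla f\|^2=G_\kappa(z).
\end{equation}
We do not know yet that this quantity is bounded. So all estimates are stated in terms of
\[
B=1+\sqrt{G_\kappa(z)} .
\]
Let $g(x,t)$ be $f(x,t)$ minus the mean of $f(\cdot,t)$ over $\Omega_t$.

\subsection{The weak norm}

The next lemma is a stationary version of the argument by which mixing gives enhanced dissipation; compare \cite{CKRZ,FI}.

\begin{lem}\label{lem:weak}
We have $\kappa\|\nabla^2f\|+\|Xf\|\le CB$ and $\|g\|_{L^2(\Omega)}\le CB\log(1/\kappa)$.
\end{lem}

\begin{proof}
Pair \eqref{eq:res} with $-\Delta f$. Since $X$ is skew-symmetric and $|[\nabla,X]f|\le C|\nabla f|$, we obtain
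\[
\kappa\|\Delta f\|^2\le C\|\nabla f\|+C\|\nabla f\|^2 .
\]
On the torus $\|\nabla^2f\|=\|\Delta f\|$, so \eqref{eq:energy} gives $\kappa\|\nabla^2f\|\le CB$. Also $z\|f\|\le B$. Hence $Xf=w_0-zf+\kappa\Delta f$ satisfies $\|Xf\|\le CB$.

The flow carries fibres of $\Omega$ to fibres and preserves area. Therefore $Xg$ is $Xf$ minus its mean over $\Omega_t$, and $\|Xg\|_{L^2(\Omega)}\le CB$. For $s>0$, Lemma \ref{lem:H1}, integrated over $t$, gives
\[
\|g\|_{L^2(\Omega)}^2=\int_\Omega g\,(g-g\circ\vp_s)+\int_\Omega g\cdot g\circ\vp_s\le CsB\|g\|_{L^2(\Omega)}+Ce^{-cs}\,\frac{B^2}{\kappa}.
\]
Choosing $s=c^{-1}\log(1/\kappa)$ completes the proof.
\end{proof}

\subsection{The strong norm}

From now on, put
\[
\eps=\kappa^{1/22}.
\]
The energy identity bounds the gradient of $f$ by $B\kappa^{-1/2}=B\eps^{-11}$. We show that the derivative along unstable leaves is smaller by a factor $\eps$, away from a small set.

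As in any Doeblin--Fortet inequality, the gain comes from the contraction in \eqref{eq:comm}. The difficulty is that $U$ is singular at $\partial\Omega$, so we need a cutoff, and the cutoff creates an error. We choose it to increase along trajectories only near the outgoing separatrices, where the Euclidean length of $U$ is small.

\begin{lem}\label{lem:DF}
There is $\zeta\in C_c^\infty(\Omega)$, with $0\le\zeta\le1$, such that $\{\zeta\ne1\}\cap\Omega$ has volume at most $C\eps^2$ and
\[
\|U(\zeta g)\|_{L^1(\Omega)}\le CB\eps^{-10}.
\]
\end{lem}

\begin{proof}
In the collars, define
\[
\zeta=1-\chi\Big(\frac\rho\eps\Big)\,\chi\Big(\frac{|\xi\eta|}{\eps^4}\Big),\qquad\text{where }\xi\eta=r\sin2\vt,
\]
and put $\zeta=1$ on the rest of $\Omega$. Then $\zeta=1$ for $\rho\ge2\eps$, which gives the bound on the volume. Also $\zeta=0$ for $\rho\le\eps^2$. Thus $Z=\zeta U$ is a smooth vector field, up to sign, supported in $\{r\ge\eps^4/2\}$. On this set, the coefficients in \eqref{eq:UV} are $\cO(\eps^{-2})$. Each derivative of these coefficients or of $\zeta$ in $(r,\vt)$ costs at most a factor $C\eps^{-4}$. Hence, in Euclidean coordinates,
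\begin{equation}\label{eq:Z}
|U\zeta|\le C\eps^{-6},\qquad \|Z\|_{C^2}\le C\eps^{-10}.
\end{equation}

Since $X(\xi\eta)=0$ and $X\rho=\gamma\rho\cos2\vt$,
\[
X\zeta=-\gamma\,\frac\rho\eps\,\chi'\Big(\frac\rho\eps\Big)\,\chi\Big(\frac{|\xi\eta|}{\eps^4}\Big)\cos2\vt .
\]
In particular, $|X\zeta|\le C$. Suppose that $X\zeta>0$ at some point. Since $\chi'\le0$, at this point $\eps\le\rho\le2\eps$, $|\xi\eta|\le2\eps^4$ and $\cos2\vt>0$. Then $|\cos\vt|\ge1/\sqrt2$, and so
\[
|\sin\vt|=\frac{|\xi\eta|}{\rho^2|\cos\vt|}\le3\eps^2 .
\]
By \eqref{eq:UV}, it follows that
\begin{equation}\label{eq:gain}
|Uf|\le C\eps|\nabla f|\qquad\text{on }\{X\zeta>0\}.
\end{equation}

Now let $q=Zf$. By \eqref{eq:comm}, $[X,Z]=(X\zeta)U-\gamma Z$. Applying $Z$ to \eqref{eq:res}, we get
\[
(z+\gamma+X-\kappa\Delta)q=(X\zeta)\,Uf+\kappa[Z,\Delta]f+Zw_0 .
\]
Multiply by $q$ and integrate. There are no boundary terms, since $q$ has compact support in $\Omega$. Dropping the non-negative terms $z\|q\|^2$ and $\kappa\|\nabla q\|^2$, we find
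\[
\gamma\|q\|^2\le\int_\Omega\zeta\,(X\zeta)\,|Uf|^2+\Big(\kappa\|[Z,\Delta]f\|+\|Zw_0\|\Big)\|q\| .
\]
By \eqref{eq:gain} and \eqref{eq:energy}, the integral is at most $C\eps^2B^2/\kappa=CB^2\eps^{-20}$. Since $Z$ is tangent to the fibres,
\[
|[Z,\Delta]f|\le C\|Z\|_{C^2}\big(|\nabla^2f|+|\nabla f|\big)
\]
for both values of $\sigma$. So, by \eqref{eq:Z}, \eqref{eq:energy} and Lemma \ref{lem:weak}, the coefficient of $\|q\|$ is at most $CB\eps^{-10}$. Therefore $\|q\|\le CB\eps^{-10}$.

Finally, $Ug=Uf$, so $U(\zeta g)=q+(U\zeta)g$. By \eqref{eq:Z} and Lemma \ref{lem:weak}, the last term has $L^1$ norm at most $CB\eps^{-6}\log(1/\kappa)\le CB\eps^{-10}$.
\end{proof}

\subsection{The continuity theorem}

We now combine the two norms. As in \cite{KL}, we follow the unperturbed dynamics for a logarithmic time and control the remainder with the strong norm.

\begin{thm}\label{thm:cont}
Suppose that Assumptions \ref{asm:A} and \ref{asm:B} hold, and let $\sigma\in\{0,1\}$. There are $C,\alpha,\kappa_0>0$ such that
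\begin{equation}\label{eq:G}
|G_\kappa(z)-D_0(e)|\le C(\sqrt z+\kappa^\alpha)\qquad\text{for all } 0<z\le1 \text{ and } 0<\kappa\le\kappa_0 .
\end{equation}
Consequently, $D_\kappa(e)=D_0(e)+\cO(\kappa^\alpha)$, and
\begin{equation}\label{eq:joint}
\frac{m_\kappa(s)}{2s}\longrightarrow D_0(e)\qquad\text{as }(s,\kappa)\to(\infty,0).
\end{equation}
\end{thm}

\begin{proof}
Define $T_1<T$ by
\[
e^{\gamma T_1}=\eps^{-10-1/3},\qquad e^{\gamma T}=\eps^{-10-2/3},
\]
and put
\[
w_T=w\circ\vp_T,\qquad \psi=\int_0^Te^{-zs}\,w\circ\vp_s\,ds .
\]
Then $(z-X)\psi=w-e^{-zT}w_T$. Since $Xh=w-w_0$,
\[
(z-X)(\psi+h)=w_0-e^{-zT}w_T+zh .
\]
Pairing \eqref{eq:res} with $\psi+h$ therefore gives
\begin{equation}\label{eq:split}
G_\kappa(z)=\la w_0,\psi+h\ra-z\la f,h\ra-\kappa\la\nabla f,\nabla(\psi+h)\ra+e^{-zT}\la f,w_T\ra .
\end{equation}
We estimate the four terms in turn.

For the first, write $w_0=w-Xh$. Using $\la Xh,h\ra=0$ and $X\psi=z\psi-w+e^{-zT}w_T$, we get
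\[
\la w_0,\psi+h\ra=\la w,\psi\ra+z\la h,\psi\ra+e^{-zT}\la h,w_T\ra .
\]
By \eqref{eq:wcorr} and \eqref{eq:D0}, this equals $D_0(e)+\cO(z+e^{-cT})$.

The second term is at most $C\sqrt z\,B$ in absolute value, by \eqref{eq:energy}.

For the third, \eqref{eq:wgrad} gives $\|\nabla(\psi+h)\|\le C(1+T)^{1/2}e^{\gamma T}$. Since $\sqrt\kappa\,e^{\gamma T}=\eps^{1/3}$,
\[
\kappa|\la\nabla f,\nabla(\psi+h)\ra|\le CB(1+T)^{1/2}\eps^{1/3}.
\]

For the fourth, recall that $w_T$ is supported in $\Omega$ and has zero mean on each fibre. Hence
\[
\la f,w_T\ra=\int_\Omega(1-\zeta)\,g\,w_T+\int_\Omega\zeta g\,w_T .
\]
By the Cauchy--Schwarz inequality and Lemmas \ref{lem:weak} and \ref{lem:DF}, the first integral is $\cO(B\eps\log(1/\kappa))$. To the second we apply Lemma \ref{lem:mix} on each fibre, with the times $T_1<T$. By Lemmas \ref{lem:weak} and \ref{lem:DF} again,
\begin{align*}
\Big|\int_\Omega\zeta g\,w_T\Big|&\le Ce^{-\gamma T_1}B\eps^{-10}+Ce^{-c(T-T_1)}B\log(1/\kappa)\\
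&=CB\Big(\eps^{1/3}+\eps^{c/(3\gamma)}\log(1/\kappa)\Big).
\end{align*}

Since $\eps$ is a power of $\kappa$ and $T$ is a multiple of $\log(1/\kappa)$, there is $\alpha\in(0,1)$ such that
\[
|G_\kappa(z)-D_0(e)|\le C(\sqrt z+\kappa^\alpha)\Big(1+\sqrt{G_\kappa(z)}\Big).
\]
This inequality first shows that $G_\kappa(z)\le C$, and then it gives \eqref{eq:G}. Letting $z\to0$ and using \eqref{eq:Laplace}, we obtain $D_\kappa(e)=D_0(e)+\cO(\kappa^\alpha)$.

It remains to prove \eqref{eq:joint}. The increments of $Y$ are stationary, so Minkowski's inequality gives
\begin{equation}\label{eq:sub}
\big|m_\kappa(s)^{1/2}-m_\kappa(s')^{1/2}\big|\le m_\kappa(s-s')^{1/2}\qquad\text{for }0\le s'\le s .
\end{equation}
In particular, $m_\kappa(s)\le2m_\kappa(s')+2m_\kappa(s-s')$. Average this over $s'\in[0,s]$, and use \eqref{eq:Laplace} and \eqref{eq:G} with $z=1/s$. For $s\ge1$ we obtain
\[
m_\kappa(s)\le\frac4s\int_0^sm_\kappa(s')\,ds'\le\frac Cs\int_0^\infty e^{-s'/s}m_\kappa(s')\,ds'\le Cs .
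\]
For $s\le1$, the bound $m_\kappa(s)\le Cs$ is clear from \eqref{eq:TK}.

Now let $s_n\to\infty$ and $\kappa_n\to0$, and put $\mathfrak m_n(a)=m_{\kappa_n}(as_n)/s_n$. Then $\mathfrak m_n(a)\le Ca$. By \eqref{eq:sub}, the functions $\mathfrak m_n$ are equicontinuous on compact sets. By \eqref{eq:Laplace} and \eqref{eq:G}, for every $z>0$,
\[
\int_0^\infty e^{-za}\mathfrak m_n(a)\,da=\frac{2\kappa_n+2G_{\kappa_n}(z/s_n)}{z^2}\longrightarrow\frac{2D_0(e)}{z^2}.
\]
By uniqueness of Laplace transforms, every locally uniform limit of a subsequence of $(\mathfrak m_n)$ equals $2D_0(e)\,a$. Taking $a=1$ gives \eqref{eq:joint}.
\end{proof}

\begin{rem}
The exponents above were chosen for convenience, and we have made no attempt to optimize $\alpha$.
\end{rem}

\part{Residual Diffusivity}\label{part:II}

In view of Theorem \ref{thm:cont}, it remains to find a velocity field that satisfies Assumptions \ref{asm:A} and \ref{asm:B} and has $D_0>0$. These requirements pull in opposite directions: the sea has to spread through the plane, while every island has to stay where it is. We meet both by stirring alternately around two interlocking lattices of circles.

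\section{Construction of the Flow}\label{sec:constr}

\subsection{The pseudo-Anosov map}

Let $a$ and $b$ be the circles of radius $2/5$ in $\T^2$ centred at $(0,0)$ and at $(\frac12,\frac12)$; see Figure \ref{fig:circles}. They cross at eight points and cut the torus into eight discs. Four of these are lenses, two have eight sides, and two have four sides.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=2]
\clip (-0.75,-0.55) rectangle (1.75,1.55);
\foreach \i in {-1,0,1,2}{\foreach \j in {-1,0,1,2}{
\draw[thick] (\i,\j) circle (0.4);
\draw[thick,dashed] (\i+0.5,\j+0.5) circle (0.4);}}
\draw[gray] (0,0) rectangle (1,1);
\end{tikzpicture}
\caption{The lifts of $a$ (solid) and $b$ (dashed), with a fundamental domain.}
\label{fig:circles}
\end{figure}

We apply Thurston's construction \cite{Thurston} to this pair. The dual cell decomposition has one vertex in each of the eight discs and one quadrilateral around each crossing. Let $P$ be its set of vertices. Identify each quadrilateral with a Euclidean square of side $\ell$, in which $a$ is the horizontal midline and $b$ is the vertical midline. This makes the topological torus $\T^2$ into a half-translation surface $(S,P)$. We take $8\ell^2<1$ and denote the flat area by $\mu$.

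Let $R$ be the rotation by a quarter turn about the origin. It preserves $a$ and $b$, and it acts freely on the crossings and on the arcs between them. So we can, and do, make all choices invariant under $R$. Then $R$ is an isometry of $S$.

The eight squares form a horizontal cylinder with core $a$, circumference $8\ell$ and height $\ell$. The shear $\left(\begin{smallmatrix}1&8\\0&1\end{smallmatrix}\right)$ of this cylinder fixes both of its boundary circles pointwise. Hence it defines a homeomorphism $\Theta_a$ of $S$. In the same way, the vertical cylinder with core $b$ gives a homeomorphism $\Theta_b$ with derivative $\left(\begin{smallmatrix}1&0\\8&1\end{smallmatrix}\right)$. The derivative of $\Theta_b\Theta_a$ is
\[
\begin{pmatrix}1&8\\8&65\end{pmatrix},
\]
which is symmetric, has determinant $1$, and has distinct positive eigenvalues. After a rotation of the charts, $\Theta_b\Theta_a$ is therefore a linear pseudo-Anosov map. It fixes $P$ pointwise. Choose $j\ge1$ such that $\Phi=(\Theta_b\Theta_a)^j$ also fixes every separatrix.

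\begin{lem}\label{lem:lift}
The map $\Phi$ has a lift $\wt\Phi:\R^2\to\R^2$ with the following properties.
\begin{enumerate}
\item It commutes with integer translations and with $R$.
\item It fixes every point of $\R^2$ lying over $P$.
\item There is a point $y$, not lying over $P$, with $\wt\Phi(y)=y-j\,(1,1)$.
\end{enumerate}
\end{lem}

\begin{proof}
The curve $a$ is contractible in $\T^2$. So the open horizontal cylinder lifts to disjoint bounded annuli, one around each lift of $a$. Define $\wt\Theta_a$ by shearing each annulus and fixing all the remaining points. This is a lift of $\Theta_a$ that commutes with integer translations and fixes the points over $P$. It also commutes with $R$, because $R$ permutes the annuli by orientation-preserving isometries. Define $\wt\Theta_b$ in the same way. Then $\wt\Phi=(\wt\Theta_b\wt\Theta_a)^j$ satisfies (1) and (2).

On the core of an annulus, the shear advances by four squares. It thus sends each of the eight crossings on that circle to the antipodal crossing. Let $y$ be a crossing of the circles centred at $0$ and at $c_0=(\frac12,\frac12)$. Then $\wt\Theta_a(y)=-y$, and this point lies on the lift of $b$ centred at $-c_0$. Hence $\wt\Theta_b(-y)=y-2c_0=y-(1,1)$. Iterating gives (3).
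\end{proof}

\subsection{The islands}

Let $p\in P$ have cone angle $k\pi$. We remove $p$ and use the coordinates of Example \ref{ex:saddle} to attach the disc
\[
I_p=\{-r_0\le r\le0\},
\]
in which the circle $\{r=-r_0\}$ is collapsed to the centre. Near the centre we use the complex coordinate $\sqrt{k(r+r_0)}\,e^{2i\vt/k}$, in which $dr\wedge d\vt$ is the standard area form. Doing this for every $p$ gives a smooth torus $\Sigma$ with a smooth area form. We choose $r_0$ so that its total area is $1$.

Define $F:\Sigma\to\Sigma$ to be $\Phi$ on $S\setminus P$. On $I_p$, define it to be the time-one map of the Hamiltonian
\[
\gamma r\sin2\vt\cdot\chi(4|r|/r_0),
\]
which vanishes near the centre. Since $\Phi$ fixes the separatrices, $F=\Psi_1$ on both sides of $\partial I_p$. Hence $F$ is a $C^\infty$ area-preserving diffeomorphism.

Let $\Pi:\Sigma\to S$ be the map that collapses each $I_p$ to $p$. It is a homotopy equivalence, and $\Pi\circ F=\Phi\circ\Pi$. By Moser's theorem \cite{Moser}, we can identify $\Sigma$ with $\T^2$ by an area-preserving diffeomorphism, in such a way that $\Pi:\T^2\to\T^2$ is homotopic to the identity. Let $\wt\Pi$ be a lift of $\Pi$, so that $\wt\Pi-\id$ is periodic. Let $\wt F$ be the lift of $F$ that satisfies $\wt\Pi\circ\wt F=\wt\Phi\circ\wt\Pi$.

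By Lemma \ref{lem:lift}(1), $\wt F$ commutes with integer translations. By Lemma \ref{lem:lift}(2), it maps each lifted island onto itself. On the sea, the displacements of $\wt F$ and $\wt\Phi$ differ by a bounded coboundary:
\begin{equation}\label{eq:cob}
\wt F^nx-x=(\wt\Phi^n-\id)(\wt\Pi x)+(\wt\Pi-\id)(x)-(\wt\Pi-\id)(\wt F^nx).
\end{equation}

\subsection{The velocity field}

\begin{prop}\label{prop:field}
There is a velocity field $u$ with period map $\wt F$. It satisfies Assumptions \ref{asm:A} and \ref{asm:B}.
\end{prop}

\begin{proof}
We first check that
\begin{equation}\label{eq:drift}
\int_{\T^2}(\wt Fx-x)\,dx=0 .
\end{equation}
Each island contributes zero, since $\wt F$ maps a bounded lift of it onto itself and preserves area. By \eqref{eq:cob}, the sea contributes $\int_S(\wt\Phi-\id)\,d\mu$. This vector is fixed by $R$, because $R$ preserves $\mu$ and commutes with $\wt\Phi$. So it is zero.

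The diffeomorphism $F$ is homotopic to the identity, and hence smoothly isotopic to it \cite{EE}. By Moser's argument \cite{Moser}, the isotopy $(F_t)_{0\le t\le1}$ can be taken to preserve area. We also take it to be constant near $t=0$ and $t=1$. Lift it to $\R^2$ starting from the identity, and subtract from each lift its mean displacement.

This gives a smooth path $\wt F_t$ of area-preserving diffeomorphisms of $\R^2$ that commute with integer translations and have zero mean displacement. Its endpoint differs from $\wt F$ by a constant vector, and this vector is zero by \eqref{eq:drift}. Define
\[
u(\cdot,t)=(\partial_t\wt F_t)\circ\wt F_t^{-1}.
\]
This field is periodic in $x$, divergence free and of zero mean. It vanishes for $t$ near $0$ and $1$, so it extends to a smooth $1$-periodic function of $t$. Its period map is $\wt F$, for which the two assumptions were verified in the previous subsection.
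\end{proof}

\section{Asymptotics of the Effective Diffusivity}\label{sec:main}

We can now prove the main result.

\begin{thm}\label{thm:main}
There is a $C^\infty$ divergence-free vector field $u(x,t)$ on $\R^2$, of zero spatial mean, $\Z^2$-periodic in $x$ and $1$-periodic in $t$, with the following property. There are constants $d>0$ and $\alpha>0$ such that the effective diffusivity of \eqref{eq:SDE} satisfies
\[
D_\kappa=d\cdot\mathrm{Id}+\cO(\kappa^\alpha)\qquad\text{as }\kappa\to0 .
\]
In particular, $u$ has residual diffusivity in every direction. Moreover, if the initial position and time are uniformly distributed over a period, then for every unit vector $e$,
\[
\frac{\E|e\cdot(Y_s-Y_0)|^2}{2s}\longrightarrow d\qquad\text{as }(s,\kappa)\to(\infty,0).
\]
\end{thm}

\begin{proof}
Let $u$ be given by Proposition \ref{prop:field}. The quantities $D_\kappa(e)$ are quadratic forms in $e$, so they are determined by three directions. By Theorem \ref{thm:cont} with $\sigma=0$, it suffices to show that $D_0(e)$ is a positive constant independent of the unit vector $e$.

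Displacements are bounded on the islands. So \eqref{eq:D0} and \eqref{eq:cob} give
\[
D_0(e)=\lim_{n\to\infty}\frac1{2n}\int_S|e\cdot(\wt\Phi^n-\id)|^2\,d\mu .
\]
By Lemma \ref{lem:lift}(1), this quadratic form is invariant under $R$. A quadratic form on $\R^2$ that is invariant under a quarter turn is a multiple of $|e|^2$. Thus $D_0(e)=d$ for some $d\ge0$.

To see that $d>0$, take $e=(1,0)$. Let $w$ and $h$ be as in Lemma \ref{lem:w}, and put
\[
\bar w(x)=\int_0^1w\circ\vp_s(x,0)\,ds=e\cdot(\wt Fx-x)+h(Fx,0)-h(x,0).
\]
This function is smooth, has compact support in $\Omega_0$, and has zero mean. So it defines a Lipschitz function on $S$, and hence a H\"older function on the subshift in (F1). By \eqref{eq:D0}, its asymptotic variance under $\Phi$, for normalized area, is $2d/\mu(S)$.

The point in Lemma \ref{lem:lift}(3) corresponds to a fixed point $x$ of $F$ in the sea, at which $\bar w(x)=-j\ne0$. The coding is finite-to-one, so this point comes from a periodic sequence. The sum of $\bar w$ along that periodic orbit is not zero. By (F2), the asymptotic variance is positive. Therefore $d>0$.
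\end{proof}

Treating time as a third space variable gives a steady example.

\begin{cor}\label{cor:3D}
Let $u$ and $d$ be as in Theorem \ref{thm:main}, and let
\[
v(x_1,x_2,x_3)=\big(u((x_1,x_2),x_3),\,1\big).
\]
This is a steady, $C^\infty$, $\Z^3$-periodic, divergence-free vector field on $\R^3$. Its effective diffusivity, measured relative to the mean drift $(0,0,1)$, equals $\diag(d,d,0)+\cO(\kappa^\alpha)$ for some $\alpha>0$.
\end{cor}

\begin{proof}
Diffusion in the flow $v$ is the process \eqref{eq:process} with $\sigma=1$. By Theorem \ref{thm:cont}, the horizontal block of its effective diffusivity is $d\cdot\mathrm{Id}+\cO(\kappa^\alpha)$. The centred vertical displacement is $\sqrt{2\kappa}\,W'_s$, so the vertical entry is $\kappa$. By the Cauchy--Schwarz inequality, the mixed entries are $\cO(\kappa^{1/2})$. We decrease $\alpha$ if necessary.
\end{proof}

\begin{rem}
The limit $d$ depends only on $\wt\Phi$ and $\mu$. It does not depend on the isotopy chosen in Proposition \ref{prop:field}, nor on the motion inside the islands. By taking $8\ell^2$ close to $1$, the total area of the islands can be made arbitrarily small.
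\end{rem}

\begin{rem}
The flows above are $C^\infty$, but the construction does not make them real-analytic. Our argument uses the exact linear structure of the sea. It does not decide whether the time-periodic cellular flows studied in \cite{BCVV,LXY} have residual diffusivity.
\end{rem}

\end{document}
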